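\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nb}{N_{\rm bad}}
\newcommand{\Nf}{N_{\rm flt}}
\newcommand{\ef}{e_{\rm fcc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sol}{sol}
\DeclareMathOperator{\vor}{vor}

\begin{document}

\title[Crystallization by the Pauli principle]{Crystallization by the Pauli principle\\ in a three-dimensional\\ continuum Falicov--Kimball model}
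\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}

\medskip
{\sl We prove crystallization in three dimensions for classical nuclei coupled to non-interacting fermions through the Schr\"odinger operator $-\Delta+\sum_{x\in X}q(\cdot-x)$. The potential $q$ is bounded, radial and compactly supported, and the fermions fill closed shells. The positions $X$ of the nuclei are arbitrary, apart from a fixed hard core. At every sufficiently low density the face-centered cubic lattice is the unique periodic ground state. On a cubic torus containing $4n^3$ nuclei, $n\ge3$, every ground state is exactly face-centered cubic.

The lattice spacing is far larger than the core, and the order is produced by the exclusion principle. The proof expands the fermionic energy in closed scattering paths and combines this with the local inequality behind the Kepler conjecture. We also take up two questions of Baker, Loss and Stolz. Nuclei confined to the cells of a cubic lattice need not sit at the centers, and attractive nuclei which share a single electron stick together.}

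\section{Introduction and Main Results}

\subsection{A continuum Falicov--Kimball model}

In the Born--Oppenheimer picture of a solid, the nuclei are classical particles which arrange themselves so as to minimize the ground state energy of the electrons. The crystallization conjecture \cite{BL} asserts that the best arrangement is periodic. We study the simplest continuum model of this kind, in which each nucleus acts on the electrons through a short range potential and the electrons feel each other only through the Pauli principle.

Let $q\in L^\infty(\R^3)$ be real, radial and supported in the ball $B_{r_0}$. No sign condition is imposed. Let $\lambda_1\le\lambda_2\le\dots\le0$ be the min-max values of $h=-\Delta+q$. We fix the number $m$ of spinless electrons per nucleus and assume that they fill \emph{closed shells}, that is,
\[
-\kappa^2:=\lambda_m<\lambda_{m+1}.
\]
The choice $m=1$ is allowed as soon as $h$ has a negative eigenvalue.

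A \emph{configuration} is a non-empty set $X\subset\R^3$ which is periodic with respect to some lattice $\Gamma$ and is $D$-separated, meaning that its points have mutual distances at least $D$. The hard core diameter $D$ will be a constant depending only on $q$ and $m$. Let $N=\#(X/\Gamma)$, and let $v(X)$ be the volume per nucleus. The ground state energy of $mN$ fermions on the torus $\T=\R^3/\Gamma$ is
\begin{multline*}
E_\Gamma(X):=\text{the sum of the lowest $mN$ eigenvalues}\\
\text{of }-\Delta+\sum_{x\in X}q(\cdot-x)\text{ in }L^2(\T).
\end{multline*}
Which configurations minimize it? The answer involves the face-centered cubic (fcc) lattice
\[
\cL=2^{-1/2}\{p\in\Z^3:\ p_1+p_2+p_3\text{ is even}\}.
\]
It has minimal distance $1$ and volume per point $v_0=2^{-1/2}$, and it contains $\sqrt2\,\Z^3$ with index $4$.

\begin{theorem}\label{thm:main}
There are $D$ and $a_0$, depending only on $q$ and $m$, with the following property. Let $a\ge a_0$, let $n\ge3$ be an integer and let $\Gamma=\sqrt2\,na\Z^3$. Then every minimizer of $E_\Gamma$ among configurations with $N=4n^3$ nuclei per period is congruent to $a\cL$.
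\end{theorem}

The crystal is not an effect of the shape of the torus. We will see that every configuration has an infinite volume energy per nucleus,
\[
e(X):=\lim_{j\to\infty}\frac{E_{j\Gamma}(X)}{j^3N}.
\]
Call two sets \emph{$\eps$-close} on a ball if every point of either set in that ball lies within $\eps$ of exactly one point of the other set.

\begin{theorem}\label{thm:bulk}
With $D$ and $a_0$ as above, let $a\ge a_0$.
\begin{itemize}
\item[(i)] Every configuration with $v(X)=v_0a^3$, whatever its period lattice, satisfies $e(X)\ge e(a\cL)$. Equality holds only if $X$ is congruent to $a\cL$.
\item[(ii)] Let $X_N$ be a minimizer with $N$ nuclei on the cubic torus of volume $Nv_0a^3$. Its energy is $Ne(a\cL)+O(N^{2/3})$ as $N\to\infty$. For every $R$ and every small $\eps>0$, all but $O(N^{2/3})$ of the nuclei $x$ have the property that $X_N$ is $\eps$-close on $B(x,R)$ to a congruent copy of $a\cL$.
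\end{itemize}
\end{theorem}

The core stays fixed as $a$ grows. It only serves to prevent the nuclei from binding at short distances, and in the crystal they exert no direct force on each other.

For the Falicov--Kimball model on a bipartite lattice, Kennedy and Lieb \cite{KL} proved that at half filling the nuclei form a chessboard. There the underlying lattice is part of the model. In the continuum, Blanc and Le Bris \cite{BLB} proved periodicity for one-dimensional models of Thomas--Fermi type. We know of no published theorem which determines the optimal positions of the nuclei in a continuum solid with Schr\"odinger electrons in dimension greater than one.

More is known for classical particles. In the plane we mention \cite{HR,Theil} and the recent preprint \cite{OAI}, and in dimensions $8$ and $24$ the universal optimality theorem \cite{CKMRV}. In three dimensions, S\"ut\H{o} \cite{Suto} found potentials with highly degenerate ground states, some of them periodic. Closest to our work is the theorem of Flatley and Theil \cite{FT}. They obtain fcc crystallization for a pair potential with a narrow well, supplemented by a three-body potential designed to reward equilateral triangles. There are also results in which only Bravais lattices compete, such as \cite{LW} for the Yukawa potential. In our problem the interaction cannot be designed. It is dictated by the Schr\"odinger operator and has many-body terms of every order.

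Our starting point was the last remark in the paper of Baker, Loss and Stolz \cite{BLS}. They showed that, with one nucleus in each cell of a cubic lattice, the energy of a single electron is lowest when the nuclei gather in the corners of the cells. This later led to localization for the random displacement model \cite{KLNS}. They stressed that true crystallization should require many electrons and the exclusion principle, and proposed the model above with one nucleus per cube. They asked whether the nuclei then sit at the centers of the cubes. They also expected that with one electron and no cubes the nuclei would stick together. The first question has a negative answer in general, while the expectation is correct for attractive potentials.

\begin{proposition}\label{prop:BLS}
{\rm(i)} Let $a$ be large, $n\ge3$ and $\Gamma=na\Z^3$. Then $a\Z^3$ does not minimize $E_\Gamma$ among the configurations in which each cube $ai+(-\frac a2,\frac a2)^3$, $i\in\Z^3$, contains the support of exactly one potential.

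{\rm(ii)} Let $q\le0$ and $D\ge2r_0$. The lowest eigenvalue of $-\Delta+\sum_{x\in X}q(\cdot-x)$ in $L^2(\R^3)$ attains its minimum over all $D$-separated sets $X$ of $N$ points. For every minimizer, the union of the closed balls of diameter $D$ centered at the points of $X$ is connected.
\end{proposition}

\subsection{Every defect has a price}\label{subsec:defects}

Theorems~\ref{thm:main} and \ref{thm:bulk} will be deduced from a single inequality. To state it, recall that a \emph{Barlow packing} is a stack of triangular layers of spacing $1$, each resting in the hollows of the previous one. A layer is a \emph{twin layer} if its two neighbors are mirror images of each other. The Barlow packings without twin layers are the copies of $\cL$.

Let $\eta\le10^{-3}$ be a small absolute constant, to be fixed in Section~\ref{sec:proof}, and let $Y$ be a periodic set. A point $x\in Y$ is \emph{good} if $Y$ is $\eta$-close on $B(x,30)$ to some Barlow packing, and \emph{bad} otherwise. A good point $x$ is \emph{faulted} if $B(x,20)$ contains two points of $Y$ whose distance lies in $[1.63,1.64]$, and \emph{cubic} otherwise. This interval contains $\sqrt{8/3}$, the distance across a twin layer. A \emph{bond} $b$ is a pair of points at distance less than $1.2$, at least one of them good. We write its length as $1+\eps_b$, so that $|\eps_b|\le2\eta$. With $\Nb$ and $\Nf$ the numbers of bad and faulted points, put
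\[
\cD(Y)=\Nb+\Nf+\sum_b\eps_b^2 .
\]
Here and below, counts and sums over periodic families are taken per period.

\begin{theorem}\label{thm:enthalpy}
There are $D$, $a_0$ and $c>0$ such that for each $a\ge a_0$ there is a pressure $P>0$ for which all configurations $X$ satisfy
\[
e(X)+Pv(X)\ \ge\ e(a\cL)+Pv(a\cL)+c\,\frac{e^{-3.3\kappa a}}{a}\,\frac{\cD(X/a)}{N}.
\]
\end{theorem}

The mechanism is as follows. The energy is a sum over closed paths from nucleus to nucleus, and a path of length $\ell$ contributes about $e^{-\kappa\ell}$. The shortest ones, which go to a neighbor and back, turn out to be repulsive. At low density this repulsion is steep, so the nuclei behave almost like hard spheres and should form a Barlow packing. In units of $a$, the closed paths in such a packing have the lengths
\begin{equation}\label{eq:lengths}
2,\quad 2\sqrt2,\quad 3,\quad 2\sqrt{8/3}\approx3.27,\quad 2+\sqrt2\approx3.41,\quad\dots
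\end{equation}
The first three occur equally often in all Barlow packings. The fourth is again a path to a nucleus and back, hence repulsive, and it occurs only at twin layers. This selects fcc.

Two difficulties stand between this picture and an exact result. First, the spheres are soft. Applying the Kepler bound after a global dilation loses a volume proportional to $N$, which would hide defects of low density. We therefore use the local inequality of Hales and Ferguson \cite{H05,FH} only near bad points, and join it to an explicit volume expansion by means of an exponential weight. Second, the first order terms of infinitely many many-body interactions have to cancel against the pressure, although no global reference lattice is available.

Several ingredients come from earlier work. The path expansion is the multiple scattering series associated with Lloyd's formula \cite{Lloyd}, and Lemma~\ref{lem:pair} is in the spirit of classical double well asymptotics \cite{Harrell,Klaus}. From \cite{Theil,FT} we take the strategy of bounding the energy below by a defect count plus squared strains, and of resumming long range terms by lattice symmetry. The distance $\sqrt{8/3}$ also enters the selection of fcc in \cite{FT}.

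\section{Preliminaries}\label{sec:prelim}

Constants $c,C$ may depend on $q$ and $m$. Unless stated otherwise they do not depend on $a$ or on the configuration. Derivatives with respect to several points are measured against the largest displacement of a point.

\subsection{The path expansion}

A \emph{path} is a sequence $(x_0,\dots,x_j)$, $j\ge1$, whose steps $x_i-x_{i-1}$ have length at least $D$. Its total length is denoted by $\ell$. It is a \emph{loop} if $x_j=x_0$. Put $\kappa'=0.9995\,\kappa$ and $e_0=\lambda_1+\dots+\lambda_m$. Counting points in shells shows that for an $r$-separated set $X$ with $r\ge1$,
\begin{equation}\label{eq:shell}
\sum_{y\in X\setminus\{x\}}e^{-\alpha|x-y|}\le C_\alpha e^{-\alpha r}\qquad(x\in X,\ \alpha>0).
\end{equation}

\begin{lemma}\label{lem:paths}
There are smooth real functions $\phi_j(x_0,\dots,x_j)$ of paths, invariant under isometries and under cyclic permutations of the steps, such that
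\begin{equation}\label{eq:phibound}
|\nabla^i\phi_j|\le C^je^{-\kappa'\ell},\qquad i=0,1,2,
\end{equation}
with $C$ independent of $D$, and such that for large $D$
\begin{equation}\label{eq:expansion}
E_\Gamma(X)=Ne_0+\sum_{x_0\in X/\Gamma}\ \sum_{j\ge1}\frac1j\sum\phi_j(x_0,\dots,x_j).
\end{equation}
The inner sum runs over the paths in $X$ with $x_j\in x_0+\Gamma$.
\end{lemma}

\begin{proof}
Choose $\varrho>0$ with $-\kappa^2+\varrho<\lambda_{m+1}$ and $\kappa^2-\varrho\ge\kappa'^2$. Let $\cC$ be the positively oriented boundary of the rectangle
\[
-\|q\|_\infty-1\le\operatorname{Re}z\le-\kappa^2+\varrho,\qquad|\operatorname{Im}z|\le1 .
\]
In this rectangle $\zeta=\sqrt{-z}$ has real part at least $\kappa'$. Write $q_1=|q|^{1/2}$ and $q_2=q_1\operatorname{sgn}q$, and let $K_\xi(z)$ be the operator in $L^2(B_{r_0})$ with kernel
\[
q_1(s)\,\frac{e^{-\zeta|\xi+s-t|}}{4\pi|\xi+s-t|}\,q_2(t).
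\]
The operator
\begin{equation}\label{eq:T}
T(z):=(1+K_0(z))^{-1}=1-q_1(h-z)^{-1}q_2
\end{equation}
is uniformly bounded on $\cC$. For $|\xi|\ge2r_0+1$ the middle factor of the kernel is smooth. Hence $K_\xi$ and its first two $\xi$-derivatives have trace norm at most $Ce^{-\kappa'|\xi|}$. Define
\[
\phi_j(x_0,\dots,x_j)=\frac{(-1)^j}{2\pi i}\oint_{\cC}\tr\big[TK_{x_0-x_1}\cdots TK_{x_{j-1}-x_j}\big]\,dz .
\]
This function is real and satisfies \eqref{eq:phibound}. It has the stated invariances because $q$ is radial and the trace is cyclic.

Let $H$ be the Schr\"odinger operator on $\T$ and $G=(-\Delta_\T-z)^{-1}$. Factor its potential as $Q_2^*Q_1$, where $Q_i:L^2(\T)\to\bigoplus_{x\in X/\Gamma}L^2(B_{r_0})$ is given by $(Q_i\psi)_x=q_i\psi(x+\cdot)$. The kernel of $G$ is the periodization of the free kernel. Thus $\cK=Q_1GQ_2^*$ satisfies $1+\cK=T^{-1}(1+S)$, where $T$ acts diagonally and
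\[
S_{xy}=\sum_{y'\in y+\Gamma,\ y'\ne x}TK_{x-y'} .
\]
For large $D$, \eqref{eq:shell} and Schur's test give $\|S\|\le\frac12$ on $\cC$. So $\cC$ lies in the resolvent set of $H$, and
\[
(H-z)^{-1}-G=-GQ_2^*(1+\cK)^{-1}Q_1G .
\]
Both $Q_1G$ and $GQ_2^*$ are Hilbert--Schmidt, and $\partial_z\cK=Q_1G^2Q_2^*$. Taking the trace and using the factorization of $1+\cK$, we get
\begin{align*}
\tr\big[(H-z)^{-1}-G\big]&=-N\tr[T\partial_zK_0]-\tr[(1+S)^{-1}\partial_zS]\\
&=N\tr\big[(h-z)^{-1}-(-\Delta-z)^{-1}\big]-\Phi'(z).
\end{align*}
Here $\Phi=\sum_{j\ge1}(-1)^{j-1}j^{-1}\tr S^j$ is analytic and single valued near $\cC$. Integration over $\cC$ shows that $H$ has exactly $mN$ eigenvalues inside $\cC$. They are the lowest ones, as $H\ge-\|q\|_\infty$. Multiplying by $z$ and integrating by parts shows that their sum is $Ne_0-\frac1{2\pi i}\oint_\cC\Phi\,dz$. Writing out $\tr S^j$ gives \eqref{eq:expansion}, which converges absolutely by \eqref{eq:shell}.
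\end{proof}

We split \eqref{eq:expansion} as
\[
E_\Gamma(X)=Ne_0+\cE(X)+\cR(X),
\]
where $\cE$ collects the loops and $\cR$ the paths that wind around the torus. The latter have length at least $L$, the length of a shortest non-zero vector of $\Gamma$. For large $D$, \eqref{eq:phibound} and \eqref{eq:shell} with $\alpha=0.0015\,\kappa$ give
\begin{equation}\label{eq:wind0}
|\cR(X)|\le Ne^{-0.998\kappa L}.
\end{equation}
In particular, the limit $e(X)$ exists and equals $e_0+\cE(X)/N$.

\subsection{Pauli repulsion}\label{subsec:pauli}

A pair of nuclei $x,y$ at distance $r$ contributes $V(r):=\phi_2(x,y,x)$ to $\cE$.

\begin{lemma}\label{lem:pair}
There is $A>0$ such that, for $i=0,1,2$,
\begin{equation}\label{eq:V}
V^{(i)}(r)=A(-2\kappa)^i\,\frac{e^{-2\kappa r}}r\,\big(1+O(r^{-1})\big).
\end{equation}
If $D$ is large, then $V$ is positive and decreasing on $[D,\infty)$, and the following holds. If $r$ is the minimal distance in $X$ and $x$ belongs to a pair at distance $r$, then deleting $x+\Gamma$ lowers $\cE$ by at least $V(r)/4$.
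\end{lemma}

\begin{proof}
Fix a unit vector $\theta$. We have $K_{\pm r\theta}(z)=(4\pi r)^{-1}e^{-\zeta r}\widetilde K_\pm(1/r,z)$, where $\widetilde K_\pm$ is analytic in $z$ and smooth in $1/r$ up to $1/r=0$. At $1/r=0$ its kernel is $q_1(s)e^{\mp\zeta\theta\cdot(s-t)}q_2(t)$. Hence
\[
V(r)=\frac1{(4\pi r)^2}\,\frac1{2\pi i}\oint_\cC e^{-2\zeta r}\tr[T\widetilde K_+T\widetilde K_-]\,dz .
\]
By \eqref{eq:T}, the trace has poles of order at most two at $\lambda_1,\dots,\lambda_m$ and no others inside $\cC$. Those below $-\kappa^2$ contribute exponentially smaller terms. The pole at $-\kappa^2$ contributes
\[
\frac{e^{-2\kappa r}}{(4\pi r)^2}\Big(\frac r\kappa f_2(1/r)+f_1(1/r)\Big),
\]
where $f_2$ and $f_1$, the coefficients of the double and the simple pole, are smooth. So \eqref{eq:V} follows once we know that $f_2(0)>0$.

Let $\{\psi_\alpha\}$ be a real orthonormal basis of $\ker(h+\kappa^2)$. The residue of $T$ at $-\kappa^2$ is $\sum_\alpha|q_1\psi_\alpha\rangle\langle q_2\psi_\alpha|$. Therefore
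\[
f_2(0)=J(\theta)J(-\theta),\qquad J(\theta):=\sum_\alpha\Big(\int q(s)\psi_\alpha(s)e^{\kappa\theta\cdot s}\,ds\Big)^2 .
\]
The eigenspace is rotation invariant, so $J$ is constant. From $\psi_\alpha=-(-\Delta+\kappa^2)^{-1}q\psi_\alpha$ we get $J=\lim_{r\to\infty}\sum_\alpha(4\pi re^{\kappa r}\psi_\alpha(r\theta))^2$. The eigenspace contains a product of a radial function and a spherical harmonic. By uniqueness for the radial equation, the radial factor is, for $r>r_0$, a non-zero multiple of the decaying free solution, which is asymptotic to $e^{-\kappa r}/r$. Hence $J>0$.

Deleting $x+\Gamma$ removes pair terms, all positive, of total size at least $V(r)/2$. By cyclic invariance, the other terms removed are bounded by the sum of $|\phi_j|$ over all loops starting at $x$ with $j\ge3$. By \eqref{eq:shell} and \eqref{eq:phibound} this is at most $\sum_{j\ge3}(Ce^{-\kappa'r})^j$, which is less than $V(r)/4$ for large $D$.
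\end{proof}

We now fix $D$ and change units. \emph{From here on lengths are measured in units of $a$, so that we work with $Y=X/a$, and $\phi_j$, $\cE$, $\cR$ are measured in units of $V(a)$.} We keep the same letters. The symbol $o(1)$ refers to $a\to\infty$ and is uniform in the configuration. Put
\[
\beta=2\kappa a,\qquad\tau=e^{-0.65\beta},\qquad U(r)=V(ar)/V(a).
\]
For large $a$ and $i=0,1,2$, the estimates \eqref{eq:V}, \eqref{eq:phibound} and \eqref{eq:wind0} give
\begin{align}
U^{(i)}(r)&=(1+o(1))(-\beta)^ir^{-1}e^{-\beta(r-1)}&&\text{for }r\ge\tfrac12,\label{eq:U}\\
|\nabla^i\phi_j|&\le e^{\beta(1-0.499\ell)}&&\text{if all steps are}\ge\tfrac12,\label{eq:phi}\\
|\cR(Y)|&\le Ne^{\beta(1-0.498L)}&&\text{if }L\ge1.\label{eq:wind}
\end{align}
In \eqref{eq:phi} we used $j\le2\ell$ to absorb $C^j$ and the powers of $a$. In a $\frac12$-separated set, at most $C^\ell$ paths of length at most $\ell$ start at a given point. So on such sets the second derivative of $\cR$ also obeys the bound \eqref{eq:wind}.

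Let $\ef(t)$ be the value of $\cE/N$ for the lattice $t\cL$. In the new units Theorem~\ref{thm:enthalpy} says that, for a suitable $P>0$,
\begin{equation}\label{eq:goal}
\cE(Y)+P|\T|-\mu N\ge c\tau\cD(Y),\qquad\mu:=\ef(1)+Pv_0 .
\end{equation}

\subsection{Cells and charts}\label{subsec:cells}

A Barlow packing is the vertex set of a face-to-face tiling by regular tetrahedra and octahedra of edge $1$, with volumes $\sqrt2/12$ and $\sqrt2/3$. Each vertex lies in eight tetrahedra and six octahedra, and each edge in two of either kind. Every point of space is within $1/\sqrt2$ of a vertex. The only distances below $\sqrt3$ are $1$ (edges), $\sqrt2$ (diagonals of octahedra) and $\sqrt{8/3}$. The last occurs all along a twin layer and nowhere else. Every triangle with unit sides is a face. In $\cL$ each face separates a tetrahedron from an octahedron.

Near a good point of $Y$, replace the vertices of each tile by the matching points of $Y$ and take the convex hull. For small $\eta$ this is again a tiling. Its members can be recognized from the mutual distances of their vertices, so they do not depend on the approximating packing. Those with a good vertex are called \emph{cells}. For a cell $Z$ we write $Z^\circ$ for the regular tile of the same kind and $\#Z$ for the number of vertices. Within distance $10$ of a cubic point there is no twin layer, so there tetrahedral and octahedral cells alternate as in $\cL$.

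The regular tetrahedron and octahedron are infinitesimally rigid, the latter by Dehn's theorem, and each has $3\#Z-6$ edges. By the inverse function theorem the edge lengths $1+\eps_b$ are smooth local coordinates for their shapes. This has two consequences. A cell with all $|\eps_b|\le s$ is within $Cs$ of a regular tile. Moreover, if $f$ is a $C^2$ function of the vertex set which is invariant under isometries, then
\begin{equation}\label{eq:cellTaylor}
f(Z)=f(Z^\circ)+\lambda_f\sum_{b\subset Z}\eps_b+O\Big(\|f\|_{C^2}\sum_{b\subset Z}\eps_b^2\Big).
\end{equation}
The coefficient $\lambda_f$ is the same for all edges because the symmetries of $Z^\circ$ permute them transitively.

An \emph{$R$-chart} at $x\in Y$ is a map $y:\cL\cap B_R\to Y$ with $y(0)=x$ and $|y(p)-x-Op|\le\frac1{100}$ for some orthogonal matrix $O$. For a vector field $u$ on $\cL$ and an edge $pp'$, let $u_{pp'}=(u(p)-u(p'))\cdot(p-p')$ be the linearized strain.

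\begin{lemma}\label{lem:chart}
There is $c_0>0$ with the following property. Let $R\ge10$. Suppose that all points of $Y\cap B(x,2R)$ are cubic and that all bonds in this ball satisfy $|\eps_b|\le s$, where $s\le c_0R^{-2}$. Then:
\begin{itemize}
\item[(a)] There is an $R$-chart at $x$ with $|y(p)-x-Op|\le CR^2s\le\frac1{200}$.
\item[(b)] The image of any $R$-chart at $x$ contains $Y\cap B(x,R-1)$. Two $R$-charts at $x$ agree on $B_{R-2}$ up to an orthogonal symmetry of $\cL$.
\end{itemize}
In addition, for every $R\ge1$:
\begin{itemize}
\item[(c)] Any vector field $u$ on $\cL$ differs on $B_R$ from an infinitesimal rigid motion by at most $CR^2\max|u_{pp'}|$, the maximum being over the edges in $B_{R+2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix a tetrahedron $Z_0$ of $\cL$ at $0$, and an isometry $g_0$ with $g_0(0)=x$ which maps it to within $Cs$ of a cell. Given $p\in\cL\cap B_R$, join $Z_0$ to a tile at $p$ by a chain $Z_0,\dots,Z_j$ of $j\le CR$ tiles in $B_{R+2}$, consecutive ones sharing a face. Suppose that the isometry $g_i$ maps $Z_i$ to within $Cs$ of a cell. The cell across the appropriate face is of the same kind as $Z_{i+1}$. So some isometry $g_{i+1}$ maps $Z_{i+1}$ to within $Cs$ of that cell, with the same matching of the common face. Then $g_i$ and $g_{i+1}$ agree up to $Cs$ on this face and send $Z_{i+1}$ to the same side of it. Hence their linear parts differ by at most $Cs$. Summing, $|g_i-g_0|\le Ci^2s$ on $Z_i$. For small $c_0$ the construction therefore stays in $B(x,2R)$. It yields a point $y(p)\in Y$ within $CR^2s$ of $g_0(p)$.

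(c) The same argument applies, with infinitesimal motions in place of isometries.

(b) A point of $Y\cap B(x,R-1)$ lies within $1/\sqrt2+\frac1{100}$ of some $y(p)$. Being good, it equals $y(p)$. So if $y'$ is a second chart, with matrix $O'$, then for $|p|\le R-2$ we have $y'(p)=y(\pi(p))$ with $|O\pi(p)-O'p|\le\frac1{50}$. Where it is defined, $\pi(p+p')-\pi(p)-\pi(p')$ is a lattice vector of length at most $\frac3{50}$, hence zero. Every non-zero vector of $\cL$ can be shortened by subtracting a unit vector of $\cL$. By induction, $\pi$ is the restriction of a linear map. This map permutes the twelve unit vectors, so it is an orthogonal symmetry of $\cL$.
\end{proof}

\subsection{The local form of the Kepler conjecture}\label{subsec:kepler}

We recall what we need from \cite[Sections 1--5]{H05} and \cite{FH}. See \cite{Lag} for an exposition and \cite{Rev} for corrections. These papers use minimal distance $2$, and we have halved all lengths.

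Let $\Lambda$ be a \emph{saturated packing}, that is, a maximal $1$-separated set. Call an edge \emph{short} if its length is at most $1.255$. Hales and Ferguson partition space into a family of simplices with vertices in $\Lambda$, the $Q$-system, and regions $\Omega(x)$, $x\in\Lambda$, which fill the rest. The $Q$-system consists of all tetrahedra with short edges and of certain \emph{quarters}, which have five short edges and one of length between $1.255$ and $\sqrt2$. An octahedron which can be cut along a diagonal into four quarters contributes the four quarters around one such diagonal. The $\Omega(x)$ are the parts outside the $Q$-system of the $V$-cells. These are Voronoi cells, modified so that they do not reach through a face of the $Q$-system or a triangle with short edges.

Each simplex $Q$ of the system has a score $\sigma(Q,x)$ at each of its vertices. Let $\sol(Q,x)$ be the solid angle, and $\delta_{\rm oct}$ the packing density of the regular octahedron. Put
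\[
w(Q,x)=\frac{\frac43\sol(Q,x)-\sigma(Q,x)}{32\,\delta_{\rm oct}},\qquad W(x)=|\Omega(x)|+\sum_{Q\ni x}w(Q,x).
\]
The score of the decomposition star at $x$ is then $\frac{16\pi}3-32\delta_{\rm oct}W(x)$. We use two properties of the scoring rules; see Section~3 of the arXiv version of \cite{FH}, in particular (3.8) and (3.9).

First, $\sum_{x\in Q}w(Q,x)=|Q|$. If $\Lambda$ is periodic we make the local choices in the construction periodically, and obtain
\begin{equation}\label{eq:sumW}
\sum_{x\in\Lambda/\Gamma}W(x)=|\T| .
\end{equation}
Second, let $Q$ be a tetrahedron with short edges or a quarter of an octahedron. Then $\sigma(Q,x)$ is one of finitely many averages of the numbers $\vor(Q,x')$, $x'\in Q$. Here $\vor(Q,x')$ is $\frac43\sol(Q,x')$ minus $32\delta_{\rm oct}$ times the volume of the part of $Q$ nearest to $x'$, continued analytically in the edge lengths.

\begin{theorem}[Hales, Ferguson {\cite[Section 1]{H05}}]\label{thm:HF}
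The score is a continuous function on the compact space of decomposition stars, and its maximum corresponds to $W=v_0$. Thus $W(x)\ge v_0$ always. In a maximizing star, the vertices joined to the center by short edges form the kissing arrangement of the fcc or of the hexagonal close packing.
\end{theorem}

A packing in which every point has one of these two kissing arrangements is a Barlow packing \cite[Section 1.3]{H12}.

\begin{lemma}\label{lem:stab}
Given $\eta$, there are $R_1\ge50$ and $c_1>0$ such that the following holds for every saturated packing $\Lambda$ and $x\in\Lambda$. If $W\le v_0+c_1$ on $\Lambda\cap B(x,R_1)$, then $\Lambda$ is $\eta/2$-close on $B(x,40)$ to a Barlow packing.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $x=0$, $R_1\to\infty$ and $c_1\to0$. A subsequence converges locally to a packing $\Lambda_\infty$. For each of its points, the stars at the approximating points accumulate at a star of maximal score. The positions of the vertices are part of the data of a star. So by Theorem~\ref{thm:HF} every point of $\Lambda_\infty$ has one of the two kissing arrangements. Thus $\Lambda_\infty$ is a Barlow packing, a contradiction.
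\end{proof}

Now let $Y$ be periodic and $(1-\delta)$-separated, with $\delta$ small. Adding $\Gamma$-orbits, we extend it to a maximal $(1-\delta)$-separated set $\Lambda$. We define $W$ on $\Lambda$ by scaling, so that \eqref{eq:sumW} holds and $W\ge(1-\delta)^3v_0$.

\begin{lemma}\label{lem:shares}
Let $\eta$ and $\delta$ be small. For each cell $Z$ with good vertices there are numbers $W(x,Z)$, indexed by its vertices, such that
\[
\sum_{x\in Z}W(x,Z)=|Z|,\qquad W(x,Z)=\frac{|Z^\circ|}{\#Z}+O\Big(\delta+\sum_{b\subset Z}|\eps_b|\Big),
\]
with an absolute implied constant. If all points of $Y$ within distance $2$ of $x\in Y$ are good, then $W(x)=\sum_{Z\ni x}W(x,Z)$.
\end{lemma}

\begin{proof}
There is no room for a point of $\Lambda\setminus Y$ within distance $25$ of a good point. In this region the short edges are the edges of the tiling, and the long edge of a quarter must be a diagonal of an octahedron. So there are three cases. The cell $Z$ is a tetrahedron of the $Q$-system, or an octahedron made of four quarters of the $Q$-system, or an octahedron which the regions $\Omega(x)$ divide among its own six vertices by the nearest point rule. Put
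\[
W(x,Z)=|\Omega(x)\cap Z|+\sum_{x\in Q\subset Z}w(Q,x).
\]
The two summation formulas are then clear.

Each $W(x,Z)$ is given by one of finitely many Lipschitz functions of $\delta$ and the edge lengths. It remains to see that each of these equals $|Z^\circ|/\#Z$ when $\delta=0$ and $Z$ is regular. In the first and third case this follows from symmetry. In a quarter of a regular octahedron, the part nearest to any vertex has density $\delta_{\rm oct}$, again by symmetry. So in the second case all values of $\vor$, and hence all scores, vanish. Then $W(x,Z)$ is proportional to the solid angle of $Z$ at $x$, which is the same for the six vertices.
\end{proof}

\section{Theorem~\ref{thm:enthalpy} implies Theorems~\ref{thm:main} and \ref{thm:bulk}}

In both theorems $|\T|=Nv_0$, so that \eqref{eq:goal} reads
\begin{equation}\label{eq:fixedvol}
\cE(Y)\ge N\ef(1)+c\tau\cD(Y).
\end{equation}

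\begin{proof}[Proof of Theorem~\ref{thm:main}]
Minimizers exist by compactness. Let $Y$ be one, with $0\in Y$. Here $\Gamma=\sqrt2\,n\Z^3\subset\cL$. Since $n\ge3$, the right side of \eqref{eq:wind} is at most
\begin{equation}\label{eq:windn}
4n^3e^{\beta(1-0.7n)}\le4n^3e^{-0.15\beta n}\,\tau .
\end{equation}
Comparing $Y$ with $\cL$ and using \eqref{eq:fixedvol} gives $\cD(Y)\le Cn^3e^{-0.15\beta n}$. For large $a$, uniformly in $n$, it follows that all points are cubic and that $s:=\max|\eps_b|\le\cD(Y)^{1/2}$ satisfies $n^3s=o(1)$. Lemma~\ref{lem:chart} gives a $10n$-chart at $0$ with $|y(p)-Op|\le Cn^2s$.

The three orthogonal generators $\gamma_i$ of $\Gamma$ belong to $Y$, so $\gamma_i=y(p_i)$ with $p_i\in\cL$. The numbers $p_i\cdot p_j$ and $\gamma_i\cdot\gamma_j$ lie in $\frac12\Z$ and differ by $O(n^3s)$, so they are equal. Hence there is an orthogonal $O'$ with $O'p_i=\gamma_i$, and $\|O-O'\|\le Cns$. The lattice $\cL'=O'\cL$ contains $\Gamma$. As the chart covers a period cell,
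\[
Y=\{p+u(p):p\in\cL'\}\quad\text{with $u$ $\Gamma$-periodic and }|u|\le Cn^2s .
\]
The reflection through any $p\in\cL'$ preserves $\cL'$ and leaves $\cR$ invariant. So the gradient of $\cR$ with respect to $u(p)$ vanishes at $u=0$. The second derivative of $\cR$ is bounded by \eqref{eq:windn}. Therefore
\[
|\cR(Y)-\cR(\cL')|\le Cn^7e^{-0.15\beta n}\tau s^2=o(1)\,\tau\cD(Y).
\]
By minimality and \eqref{eq:fixedvol},
\[
0\ge(\cE+\cR)(Y)-(\cE+\cR)(\cL')\ge(c-o(1))\,\tau\cD(Y).
\]
Thus $s=0$ and $Y=\cL'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
The inequality in (i) follows from \eqref{eq:fixedvol}. In the case of equality $\cD(Y)=0$. Then Lemma~\ref{lem:chart}, with $s=0$ and $R\to\infty$, shows that $Y$ is congruent to $\cL$.

In (ii) constants may depend on $a$. Put $n=\lceil(N/4)^{1/3}\rceil$. The torus carries a lattice $t\cL$ with $4n^3=N+O(N^{2/3})$ points, where $t=1-O(N^{-1/3})$. Delete the surplus points. By \eqref{eq:phi}, $\ef$ is Lipschitz near $1$ and each deletion changes $\cE$ by $O(1)$. This gives a competitor with $\cE\le N\ef(1)+O(N^{2/3})$. By \eqref{eq:wind}, $\cR\to0$ as $N\to\infty$. Now \eqref{eq:fixedvol} yields the energy asymptotics, and also $\cD=O(N^{2/3})$ for minimizers. For fixed $R$ and $s>0$, the hypothesis of Lemma~\ref{lem:chart} fails for at most $C(R,s)\cD$ points. This proves the last claim.
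\end{proof}

\section{Proof of Theorem~\ref{thm:enthalpy}}\label{sec:proof}

Put $\delta=2\beta^{-1}\log\beta$. In the three lemmas of this section $Y$ is periodic and $(1-\delta)$-separated. The general case is reduced to this one at the end. We begin with the volume.

\begin{lemma}\label{lem:volume}
There is an absolute constant $C_1$ such that for every small $\eta$ there are $c_2>0$ and $R_2$ with the following property. Let $\cB$ be the set of bonds whose endpoints are both farther than $R_2$ from all bad points. If $a$ is large, then
\[
|\T|\ge v_0N+c_2\Nb+\sum_{b\in\cB}\Big(\frac{\sqrt2}4\eps_b-C_1\eps_b^2\Big).
\]
\end{lemma}

\begin{proof}
In this proof $C$ denotes absolute constants. Let $\Lambda\supset Y$ and $W$ be as in Lemma~\ref{lem:shares}. Let $d(x)\in[0,\infty]$ be the distance from $x$ to the set of bad points, and $d_0=R_1+100$. With small parameters $\nu,t\in(0,1)$ define
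\[
\omega(x)=\min\{1,te^{\nu d(x)}\}\quad\text{if $x\in Y$ and $d(x)>d_0$},
\]
and $\omega(x)=0$ for all other $x\in\Lambda$. We will have $te^{\nu(d_0+2)}\le1$. Put $R_2=\nu^{-1}\log(1/t)+2$. We split the sum \eqref{eq:sumW} with the weights $1-\omega$ and $\omega$.

\emph{The weight $1-\omega$.} For small $\delta$, Lemma~\ref{lem:stab} shows that within distance $R_1$ of each bad point there is a point of $\Lambda\setminus Y$, or a point with $W\ge(1-\delta)^3(v_0+c_1)$. Such a point has $\omega=0$, and it serves at most $CR_1^3$ bad points. At most $CR_2^3\Nb$ points of $Y$ have $\omega<1$. Hence
\begin{equation}\label{eq:near}
\sum_{x\in\Lambda}(1-\omega(x))W(x)\ge v_0\sum_{x\in Y}(1-\omega(x))+(c_3-C\delta R_2^3)\Nb,
\end{equation}
where $c_3>0$ depends on $\eta$ but not on $\nu$ or $t$.

\emph{The weight $\omega$.} Apply \eqref{eq:cellTaylor} to the volume. By homogeneity its coefficient is $3|Z^\circ|$ divided by the number of edges. This is $\sqrt2/24$ for tetrahedra and $\sqrt2/12$ for octahedra. The four cells around a bond thus give the total coefficient $\sqrt2/4$. Also, the fourteen cells at a point satisfy $\sum|Z^\circ|/\#Z=v_0$.

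Let $Z$ be a cell on whose vertices $\omega$ is not identically zero, and let $\osc_Z\omega$ be the oscillation of $\omega$ over these vertices. For any vertex $x'$, Lemma~\ref{lem:shares} gives
\begin{multline*}
\sum_{x\in Z}\omega(x)\Big(W(x,Z)-\frac{|Z^\circ|}{\#Z}\Big)\\
=\omega(x')\big(|Z|-|Z^\circ|\big)+O\Big(\osc_Z\omega\sum_{b\subset Z}(|\eps_b|+\delta)\Big).
\end{multline*}
Let $\omega_b$ be the value of $\omega$ at one endpoint of $b$. After expanding $|Z|-|Z^\circ|$ we may replace $\omega(x')$ by $\omega_b$ in the terms belonging to $b$, with an error of the same form. Summation over the cells gives
\begin{multline}\label{eq:far}
\sum_{x\in Y}\omega(x)(W(x)-v_0)\ge\sum_b\omega_b\Big(\frac{\sqrt2}4\eps_b-C_1\eps_b^2\Big)\\
-C\sum_Z\osc_Z\omega\sum_{b\subset Z}(|\eps_b|+\delta).
\end{multline}

The cells with a vertex in $\{d\le d_0\}$ contribute at most $Cte^{\nu(d_0+2)}d_0^3\Nb$ to the last sum. For the other cells, $\osc_Z\omega\le C\nu\omega_b$ for each edge $b$. If $b\in\cB$, then $\omega=1$ on all cells containing $b$, so $b$ contributes exactly the term in the lemma. Every bond has $\eps_b\ge-\delta$, hence $\eps_b\ge|\eps_b|-2\delta$. So a bond $b\notin\cB$ contributes at least
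\[
\omega_b\Big(\frac{\sqrt2}4-2\eta C_1-C\nu\Big)|\eps_b|-C\delta\ \ge\ -C\delta,
\]
provided $\eta$ and $\nu$ are below absolute constants. There are at most $CR_2^3\Nb$ such bonds.

Adding \eqref{eq:near} and \eqref{eq:far} gives the claimed inequality, with
\[
c_3-Cte^{\nu(d_0+2)}d_0^3-C\delta R_2^3
\]
as the coefficient of $\Nb$. Choose $t$ so that the second term is at most $c_3/4$ in size. This fixes $R_2$. For large $a$ the same bound holds for the third term, and we take $c_2=c_3/2$.
\end{proof}

We now fix $\eta$, so small that all of the above applies and
\begin{equation}\label{eq:eta}
\frac1{16\eta}\ge3C_1+1 .
\end{equation}
Thus $c_2$ and $R_2$ are constants from now on.

To treat the energy we cut the loops at a length between the fourth and the fifth entry of \eqref{eq:lengths}. Choose a smooth partition of unity $\chi_0+\sum_{k\ge4}\chi_k=1$ on $[0,\infty)$, with uniformly bounded first and second derivatives. We require that $\chi_0=1$ on $[0,3.35]$, that $\chi_0=0$ on $[3.38,\infty)$, and that $\chi_k$ is supported in $[k-1,k+1]$. Put
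\[
F_k(x,Y)=\sum_{j\ge2}\frac1j\sum_{\text{loops in $Y$ from $x$}}\chi_k(\ell)\,\phi_j,\qquad\text{so that}\quad\cE=\sum_k\sum_xF_k(x,Y).
\]
For $k\ge4$, $F_k(x,Y)$ involves only points within distance $(k+1)/2$ of $x$. By \eqref{eq:phi}, on $\frac12$-separated sets $F_k$ and its first two derivatives are bounded by
\[
M_k=C^ke^{\beta(1-0.499\max\{3.35,\,k-1\})}.
\]
Since $0.499\cdot3.35>1.67$,
\begin{equation}\label{eq:Mk}
\sum_{k\ge4}k^{15}M_k\le Ce^{-0.67\beta}=o(1)\,\tau .
\end{equation}

\begin{lemma}\label{lem:tail}
Let $k\ge4$ and $\lambda^{(k)}=\frac16\frac d{dt}F_k(0,t\cL)|_{t=1}$. Then $|\lambda^{(k)}|\le Ck^2M_k$ and
\[
\Big|\sum_xF_k(x,Y)-NF_k(0,\cL)-\lambda^{(k)}\sum_b\eps_b\Big|\le Ck^{15}M_k\,\cD(Y).
\]
\end{lemma}

\begin{proof}
Regard $F_k(0,\cL)$ as a function of the displacements $u(p)$ of the points $p\in\cL\cap B_k$, including the starting point $0$. Its differential vanishes on infinitesimal rigid motions. By Lemma~\ref{lem:chart}(c) and the Hahn--Banach theorem,
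\begin{equation}\label{eq:dF}
dF_k[u]=\sum_{pp'}c_{pp'}u_{pp'},\qquad\sum_{pp'}|c_{pp'}|\le Ck^2M_k,
\end{equation}
with coefficients supported on the edges in $B_{k+2}$. Averaging over the orthogonal symmetries of $\cL$, we may assume that the coefficients are invariant under them. The choice $u(p)=p$ shows that $\sum c_{pp'}=6\lambda^{(k)}$. The symmetries permute the six edge directions transitively. Hence
\begin{equation}\label{eq:direction}
\text{the sum of $c_{pp'}$ over the edges of any one direction is $\lambda^{(k)}$.}
\end{equation}

Call $x\in Y$ \emph{regular} if the hypothesis of Lemma~\ref{lem:chart} holds at $x$ with $R=5k$. An irregular point is within distance $10k$ of a non-cubic point or of a bond with $|\eps_b|>ck^{-2}$. So there are at most $Ck^7\cD$ irregular points, and for these we use $|F_k|\le M_k$.

For regular $x$ let $y_x$ be the chart of Lemma~\ref{lem:chart}(a), and let $s_x$ be the largest $|\eps_b|$ in $B(x,10k)$. After an isometry, $y_x(p)=p+u(p)$ with $|u|\le Ck^2s_x$. The bond $y_x(pp')$ has strain $u_{pp'}+O(k^4s_x^2)$. Taylor's formula and \eqref{eq:dF} give
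\[
F_k(x,Y)=F_k(0,\cL)+\sum_{pp'}c_{pp'}\eps_{y_x(pp')}+O(k^6M_ks_x^2).
\]
The errors add up to at most $Ck^9M_k\sum_b\eps_b^2$. The linear terms add up to $\sum_b\alpha_b\eps_b$, where $\alpha_b$ is the sum of the coefficients which $b$ receives from all regular $x$. Clearly $|\alpha_b|\le Ck^5M_k$.

Suppose that all points within distance $2k$ of $b$ are regular. Let $y$ be the chart at an endpoint of $b$, so that $b$ is the image of an edge $\mathsf e$ at $0$. The points which can contribute to $\alpha_b$ are the $x=y(p)$ with $|p|\le k+3$. For each of them $y(p+\cdot)$ is a $3k$-chart at $x$. By Lemma~\ref{lem:chart}(b) it agrees with $y_x$ on $B_{k+2}$ up to a symmetry of $\cL$. Since the coefficients are invariant, $x$ contributes the coefficient of the edge $\mathsf e-p$. Summing over $p$ and using \eqref{eq:direction} gives $\alpha_b=\lambda^{(k)}$.

This applies to all but $Ck^{10}\cD$ bonds, and the lemma follows.
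\end{proof}

\begin{lemma}\label{lem:energy}
Define $\lambda$ by $\ef'(1)=6(U'(1)+\lambda)$. Then $\lambda=o(1)$, $\ef(1)=6+o(1)$, and for large $a$
\begin{multline*}
\cE(Y)\ge N\ef(1)+\sum_{b\in\cB}\big(U(1+\eps_b)-1+\lambda\eps_b\big)\\
+c\tau\Nf-C\Nb-o(1)\sum_b\eps_b^2 .
\end{multline*}
\end{lemma}

\begin{proof}
As $4(1-\delta)>3.38$, only pairs and triangles occur in $F_0$. All pair terms are positive. We keep the bonds in $\cB$, the diagonals of octahedral cells, and the pairs with distance in $[1.63,1.64]$. For all of these $\chi_0=1$. There are at least $c\Nf$ pairs of the last kind, and by \eqref{eq:U} each contributes at least $\tau$.

A triangle with a good vertex and perimeter below $3.38$ is a face of exactly two cells, by \eqref{eq:lengths}, and it has $\chi_0=1$. The triangles without a good vertex contribute $O(\Nb)$. For a cell $Z$ let $f(Z)$ be half the sum of the triangle terms of its faces, plus the pair terms of its three diagonals if $Z$ is an octahedron. Then
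\begin{equation}\label{eq:core}
\sum_xF_0(x,Y)\ge\sum_{b\in\cB}U(1+\eps_b)+\sum_Zf(Z)+c\tau\Nf-C\Nb .
\end{equation}

By \eqref{eq:phi}, $\|f\|_{C^2}=o(1)$ near the regular tetrahedron $Z_{\rm t}$ and the regular octahedron $Z_{\rm o}$. Let $\lambda_{\rm t}$ and $\lambda_{\rm o}$ be the corresponding coefficients in \eqref{eq:cellTaylor}. Up to errors $O(\Nb)$ there are $6N$ bonds in $\cB$, $2N$ tetrahedral cells and $N$ octahedral cells. Each bond lies in two cells of either kind. Hence
\begin{multline*}
\sum_Zf(Z)=N\big(2f(Z_{\rm t})+f(Z_{\rm o})\big)+2(\lambda_{\rm t}+\lambda_{\rm o})\sum_{b\in\cB}\eps_b\\
+o(1)\sum_b\eps_b^2+O(\Nb).
\end{multline*}
For $t$ near $1$ the same decomposition is exact for the lattice $t\cL$:
\[
\ef(t)=6U(t)+2f(tZ_{\rm t})+f(tZ_{\rm o})+\sum_{k\ge4}F_k(0,t\cL).
\]
So $\ef(1)=6+o(1)$, and differentiation gives
\[
\lambda=2(\lambda_{\rm t}+\lambda_{\rm o})+\sum_{k\ge4}\lambda^{(k)}=o(1).
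\]
Now add to \eqref{eq:core} the estimates of Lemma~\ref{lem:tail} for all $k\ge4$. The bonds outside $\cB$ contribute $O(\Nb)$. By \eqref{eq:Mk} the remaining error is $o(1)\,\tau\cD$, which is absorbed by the last three terms of the claimed inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:enthalpy}]
We prove \eqref{eq:goal} with $P=-\ef'(1)/(3v_0)$. By Lemma~\ref{lem:energy} and \eqref{eq:U},
\[
\frac{\sqrt2}4P=-U'(1)-\lambda,\qquad P=(2\sqrt2+o(1))\beta,\qquad\mu=(2+o(1))\beta .
\]

Suppose first that $Y$ is $(1-\delta)$-separated. Put $\Psi(\eps)=U(1+\eps)-1-U'(1)\eps$. Adding $P$ times the inequality of Lemma~\ref{lem:volume} to that of Lemma~\ref{lem:energy} gives
\begin{multline}\label{eq:final}
\cE(Y)+P|\T|-\mu N\ge\sum_{b\in\cB}\big(\Psi(\eps_b)-3\beta C_1\eps_b^2\big)\\
+(c_2P-C)\Nb+c\tau\Nf-o(1)\sum_b\eps_b^2 .
\end{multline}
By \eqref{eq:U}, $\Psi$ is convex on $[-\frac12,\infty)$ and $\Psi''\ge\beta^2/4$ on $[-\frac12,\frac1\beta]$. So $\Psi(\eps)\ge\beta^2\eps^2/8$ on the latter interval, and $\Psi(\eps)\ge\beta\eps/8$ for $\eps\ge1/\beta$. For $|\eps|\le2\eta$ and large $a$ it follows that
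\[
\Psi(\eps)\ge\frac{\beta\eps^2}{16\eta}\ge(3C_1+1)\beta\eps^2,
\]
by \eqref{eq:eta}. Since $P\to\infty$ and only $O(\Nb)$ bonds lie outside $\cB$, the right side of \eqref{eq:final} is at least $c\tau\cD(Y)$.

Now let $Y$ be arbitrary. As long as its minimal distance is below $1-\delta$, delete the orbit of a point of a closest pair. By Lemma~\ref{lem:pair} each step lowers $\cE$ by at least $U(1-\delta)/4=(\frac14+o(1))\beta^2\ge2\mu$. So it lowers $\cE-\mu N$ by at least $\mu$. We end with a $(1-\delta)$-separated set $Y'$ of $N'$ points per period. It satisfies \eqref{eq:goal}, trivially so if it is empty. The deletions affect the status of a point of $Y'$ only if a deleted point lies within distance $31$. Hence $\cD(Y)\le\cD(Y')+C(N-N')$, and
\[
\cE(Y)+P|\T|-\mu N\ge c\tau\cD(Y')+\mu(N-N')\ge c\tau\cD(Y).\qedhere
\]
\end{proof}

\section{Proof of Proposition~\ref{prop:BLS}}

(i) We use the units of Section~\ref{subsec:pauli}, so that $Y=\Z^3$ and $\Gamma=n\Z^3$. Shift one horizontal layer of the torus by $(\frac14,0,0)$. For large $a$ every support stays in its cube. By \eqref{eq:wind}, $\cR=o(1)$ for both configurations, uniformly in $n\ge3$. In $\cE$ only the loops visiting the shifted layer change. Apart from pairs at distance $1$, these loops have length at least $2\sqrt{17/16}>2.06$ in both configurations. By \eqref{eq:phi} they contribute $o(1)\,n^2$. The shift destroys $2n^2$ pairs at distance $1$ and creates none. So it lowers the energy by $(2-o(1))n^2$.

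(ii) Here we use the original units. Along a subsequence, a minimizing sequence splits into clusters which converge up to translations and recede from each other. By the IMS localization formula, the infimum is the lowest eigenvalue of one of the limiting clusters. Completing that cluster to $N$ nuclei cannot raise the eigenvalue, because $q\le0$. So a minimizer $X$ exists.

Let $-\zeta^2<0$ be its eigenvalue, $\psi>0$ its eigenfunction and $q_X$ its potential. Suppose that $X=X_1\cup X_2$, with both parts non-empty and all distances between them greater than $D$. The Birman--Schwinger operator $|q_X|^{1/2}(-\Delta+\zeta^2)^{-1}|q_X|^{1/2}$ has the eigenvalue $1$, with eigenfunction $|q_X|^{1/2}\psi$. Translate $X_2$, together with the part of this function which it carries, by a small vector $\xi$. The norm of the function is unchanged. The quadratic form changes by $2(I(\xi)-I(0))$, where
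\[
I(\xi)=\iint(|q_{X_1}|\psi)(s)\,\frac{e^{-\zeta|s-t-\xi|}}{4\pi|s-t-\xi|}\,(|q_{X_2}|\psi)(t)\,ds\,dt .
\]
The two supports have positive distance, so $\Delta I=\zeta^2I>0$ near $0$. Hence $I(\xi)>I(0)$ for some arbitrarily small $\xi$. By the Birman--Schwinger principle the translated configuration has an eigenvalue below $-\zeta^2$, a contradiction. \qed

\section{Discussion: Scope and open problems}

(i) Spin can be included. With two electrons per orbital the energy doubles and the minimizers are the same.

(ii) Low density can be traded for strong coupling. Replacing $q(x)$ by $t^2q(tx)$ divides $D$ and $a_0$ by $t$. Moreover, Theorem~\ref{thm:main} stays true if the core is enlarged to any diameter not exceeding $a$. So for any given density, and any hard core which leaves room for the lattice, all sufficiently deep and narrow wells of this form crystallize. In the same way, Proposition~\ref{prop:BLS}(i) applies to such wells in the unit cubes of \cite{BLS}.

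(iii) Our proof gives no value for $a_0$, because Lemma~\ref{lem:stab} rests on compactness. That lemma uses the equality case in Theorem~\ref{thm:HF}, which belongs to the original computer-assisted proof of Hales and Ferguson. The density bound alone would not be enough for our argument.

(iv) Closed shells are essential to our method. For a partly filled shell the Fermi level lies inside a band, no contour separates the occupied states from the empty ones, and the effective interaction should have long range. We have no results for such metals. Nor do we treat cores small enough to let molecules form.

(v) For non-radial $q$ the constant in \eqref{eq:V} depends on the direction. We expect a slightly strained fcc lattice with a preferred orientation. We also expect Theorems~\ref{thm:main} and \ref{thm:bulk} to survive a short range repulsion between the electrons. The geometric part of the proof uses only the conclusions of Lemmas~\ref{lem:paths} and \ref{lem:pair}, so the task is to find an expansion with the same decay rates for interacting electrons. Long range order at positive temperature remains open for this model.

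\end{document}
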